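# Infinite finitely presented groups of bounded exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large odd $m$ we construct a finitely presented group that satisfies the law $x^{m^5}=1$ and contains every finitely generated recursively presented group of exponent $m$. In particular, there exist infinite finitely presented groups of finite exponent.

## 1. Introduction

A group has *exponent* $n$ if it satisfies the law $x^n=1$. Novikov and Adian [NA] proved that the free Burnside group $B(r,m)$ is infinite for $r\ge2$ and large odd $m$. The finitely presented Burnside problem, attributed to Novikov, asks for an infinite finitely presented periodic group. Its strong form asks for one of finite exponent.

The closest earlier results are the following.

- Ivanov constructed weakly finitely presented periodic groups that are not locally finite, first of unbounded exponent [I1] and then of large odd exponent [I2]. They are not finitely generated.
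- Olshanskii and Sapir [OS] constructed finitely presented extensions of infinite groups of finite exponent by $\mathbb Z$.
- Olshanskii [O] proved Higman's embedding theorem inside Burnside varieties of large odd exponent. There the law is imposed in addition to the finitely many relations.
- To my knowledge, OpenAI announced in 2026 an infinite finitely presented periodic group of unbounded exponent. I have not been able to consult that manuscript, and nothing here depends on it.

We solve the strong form of the problem.

**Theorem.** *For every sufficiently large odd $m$ there is a finitely presented group of exponent $m^5$ that contains every finitely generated recursively presented group of exponent $m$.*

The presentation is an ordinary one: the law follows from finitely many relations.

**Corollary.**

1. *For every odd prime $p$ there is an infinite finitely presented $p$-group of finite exponent.*
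2. *A finitely generated group of odd exponent is recursively presented if and only if it embeds in a finitely presented group of odd exponent.*
3. *Some finitely presented group of finite exponent is non-amenable and has unsolvable word problem.*

For (3), use the non-amenability of $B(2,m)$ [A2] and the groups with unsolvable word problem in [O]. Prime exponents and $2$-groups are not covered.

**Idea of the proof.** Take three copies $A_1,A_2,A_3$ of $B(4,m)$ and put $n=m^5$. For each word $w$ in their generators, fill the loop $w^n$ with a disc. Its interior edges carry generic elements of the $A_a$, and each face involves only two of the three groups. The faces avoiding $A_c$ define a recursively presented group $K_c$. Embed $K_c$ in a group $P_c$, finitely many of whose relations imply all relations of $K_c$. Finally, equate the generators of $P_c$ to words in the $A_a$. This gives a finitely presented group of exponent $n$.

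The work is to show that this group does not collapse. By induction on the number of discs, we construct groups with hyperbolic Cayley graphs and fixed constants, for *all* overgroups $P_c$ in a first-order class. A new disc is first attached with nonstandard edge labels. Since hyperbolicity is local, the completeness theorem then yields actual labels, computably.

**Results used.** We use standard hyperbolic geometry, Bass–Serre theory, elementary model theory, the small cancellation theorem stated in Section 2, and the following results. Here $m$ is large and odd.

- **(E1)** [NA, A1] For $r\ge2$, the group $B(r,m)$ is infinite and has solvable word problem.
- **(E2)** [O] There is a group $E=H/H^m$, with $H$ finitely presented, that contains every finitely generated recursively presented group of exponent $m$.
- **(E3)** [I1, Lemmas A and B] Such a group $E$ maps to a finitely presented group $\tilde U$ so that $E\to U=\tilde U/\tilde U^{m^3}$ is injective.
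- **(E4)** [G, P] From $\kappa$ and a bound on the lengths of the relators one can compute $a$ and $\kappa'\ge\kappa$ with the following property. If every trivial word $w$ of area at most $a$ has area at most $\kappa|w|$, then every trivial word has area at most $\kappa'|w|$. The proof uses only subdiagrams of one minimal diagram, so the presentation may be infinite.

**Conventions.** The letter $C$ denotes an absolute constant, and $C(\cdot)$ a constant depending only on its arguments. Both may change from line to line, and neither depends on the exponent.

Cosets of different members of a family of subgroups count as distinct. A family is *malnormal* if no nontrivial element stabilizes two distinct cosets. A *star of groups* is a tree of groups with a centre adjacent to all other vertices; we use the same name for its fundamental group.

In Sections 2 and 3, $n$ is any sufficiently large odd integer and *torsion* means $g^n=1$. Those sections will be applied both to $m$ and to $m^5$.

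## 2. Good groups

A *marked group* $(G,S)$ is a group with a symmetric generating set containing $1$, usually infinite. We write $\tau$ for stable translation length. Geodesics and axes are understood up to the usual bounded errors. For an isometry $g$ of a $\delta$-hyperbolic length space and $j\ge1$, some point is moved at most $j\tau(g)+C\delta$ by all of $g,\dots,g^j$.

**Definition 2.1.** An action on a $\delta$-hyperbolic length space is *$(\delta,D,\varepsilon)$-good* if the following hold, where $\operatorname{Min}(g)=\{x:d(x,gx)\le1000\delta\}$.

- **(G1)** Every element is torsion or has $\tau\ge\varepsilon$.
- **(G2)** If $g\ne1$ is torsion, then $\operatorname{diam}\operatorname{Min}(g)\le D$. If $g$ is loxodromic, then $\operatorname{Min}(g)$ lies within $D$ of an axis.
- **(G3)** If $g,h$ do not commute, then $\operatorname{diam}(\operatorname{Min}(g)\cap\operatorname{Min}(h))\le D$.

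A marked group is good if its action on its Cayley graph is; in that case we take $\delta,D\ge1\ge\varepsilon$. It is *$R$-good* if one can take $\delta,D,1/\varepsilon\le R$.

Free groups marked by a basis are $C$-good. So are groups of exponent $n$ marked by all their elements.

**Lemma 2.2.** *In a good action, the stabilizer $E(g)$ of the pair of endpoints of a loxodromic $g$ is infinite cyclic. For $r\ge\delta$, conditions (G2) and (G3) remain true with $r$ in place of $1000\delta$ and $D+Cr$ in place of $D$.*

*Proof.* An element exchanging the endpoints would be torsion of even order, which is impossible. A torsion element fixing both moves the axis at most $1000\delta$, so it is trivial. Commutators in $E(g)$ also move the axis at most $1000\delta$, so they commute. Thus $E(g)$ is metabelian, and its Busemann quasimorphism is a homomorphism. By (G1) it is injective with discrete image.

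The extension of (G2) holds because displacement grows with slope $2$ away from the set where it is almost minimal. Now let $g,h$ move the ends of a geodesic of length greater than $D+Cr$ by at most $r$. They act on its middle as approximate translations. Hence $u=[g,h]$, $gug^{-1}$ and $huh^{-1}$ move the middle at most $1000\delta$. If $u\ne1$, then $u$ is loxodromic and commutes with both conjugates. So $g,h\in E(u)$, and $u=1$ after all. ∎

Goodness therefore passes through equivariant quasi-isometries. The new $D$ is an affine function of the old one, and neither the new $\delta$ nor the new $D$ depends on $\varepsilon$. In particular, if $(G,S)$ is $(\delta,D,\varepsilon)$-good, then
$$(G,S^\mu)\ \text{ is }\ \big(C(1+\delta/\mu),\ C(1+(D+\delta)/\mu),\ \varepsilon/\mu\big)\text{-good}.\tag{1}$$

**Lemma 2.3 (locality).** *Given $\delta',\delta,D,\varepsilon$, there is a finite list of conditions on boundedly many elements of bounded length with these properties. They hold in every $(\delta,D,\varepsilon)$-good marked group. Any marked group that satisfies them and has a $\delta'$-hyperbolic Cayley graph is $(C\delta,C(D+\delta),\varepsilon/C)$-good.*

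*Proof.* With suitable absolute constants, take the following conditions.

- Geodesic hexagons of perimeter at most $C\delta'$ are $C\delta$-thin.
- If $|g^i|\le C\delta$ for all $1\le i\le C'\delta/\varepsilon$, then $g^n=1$.
- No two points at distance $D+C'\delta$ are both moved at most $C\delta$ by a nontrivial torsion element, or by two noncommuting elements.
- No nontrivial element moves all three ends of a geodesic tripod with legs $D+C'\delta$ by at most $C\delta$.

Any point on a side of a geodesic triangle lies on such a hexagon, made of subsegments of the sides and of auxiliary segments far from the point. So the first condition gives $C\delta$-hyperbolicity. The second gives (G1). The others give (G2) and (G3), because displacement is quasiconvex. ∎

**Lemma 2.4.** *Let $\Gamma$ be a star of $(\delta,D,\varepsilon)$-good groups $(G_v,S_v)$, where each $S_v$ contains the adjacent edge groups. Suppose no nontrivial element fixes a path of length $6$ in the Bass–Serre tree. Then $(\Gamma,\bigcup S_v)$ is $(C\delta,C(\delta)D,\varepsilon/C)$-good, and elements with $\tau<1/C$ are conjugate into vertex groups.*

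*Proof.* The Cayley graph consists of Cayley graphs of vertex groups, glued in a tree-like pattern along sets of diameter at most $1$. Any such graph is $C\delta$-hyperbolic. Indeed, a gluing set separating two corners of a geodesic triangle meets two of its sides, and what remains in one piece is a geodesic polygon with at most six sides. The projection to each piece is $1$-Lipschitz. This gives (G1) and the last assertion.

Consider elements moving both $x$ and $y$ by at most $r=C\delta$. If $x,y$ are more than $Cr$ apart in the tree, these elements translate a long common segment of it. A torsion element among them, or a commutator of two, then fixes a path of length $6$ and is trivial.

Otherwise, if $d(x,y)>C(\delta)D$, the projections of $x,y$ to some piece are more than $D+Cr$ apart. Each of our elements preserves this piece, since it sends it to a piece between $x$ and $y$ with a similarly large projection and almost the same distance from $x$. Now apply Lemma 2.2 in the vertex group.

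It remains to check (G2) for loxodromic $g$. If $g$ is hyperbolic on the tree, then $\tau(g)\ge1/C$, so $\operatorname{Min}(g)$ lies within $C(\delta)$ of an axis. Otherwise $g$ fixes a unique vertex, because edge groups are torsion. Every path from $x$ to $gx$ meets the corresponding piece, and Lemma 2.2 applies there. ∎

### Filling

We use geometric small cancellation theory, due to Delzant and Gromov [DG], in the form given in [C, §§4–5] and [DGO, §5].

**Small cancellation theorem.** *There are constants $\delta_0,\Delta_0,\delta_1,\rho$, with $\rho\ge10^{20}\delta_1$, with the following property. Let $G$ act on a $\delta_0$-hyperbolic graph $X$. Take an invariant family of strongly quasiconvex subgraphs $Y$ whose $20\delta_0$-neighbourhoods overlap in diameter at most $\Delta_0$. Take an equivariant family $N_Y\trianglelefteq\operatorname{Stab}Y$ whose nontrivial elements move every point at least $10\pi\sinh\rho$. Let $N$ be generated by the $N_Y$. Form $\dot X$ by attaching a hyperbolic cone of radius $\rho$ to each $Y$, and put $\bar X=\dot X/N$. Then:*

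- **(S1)** *The spaces $\dot X,\bar X$ are $\delta_1$-hyperbolic. The apex stabilizers in $G/N$ are the groups $\operatorname{Stab}Y/N_Y$.*
- **(S2)** *If $x$ is at least $\rho/2$ from every apex, its $\rho/20$-ball maps isometrically onto the corresponding ball in $\bar X$, and nontrivial elements of $N$ move $x$ at least $\rho/5$.*
- **(S3)** *Points of $X$ at distance $t\le\rho$ in $\dot X$ are at distance at most $\pi\sinh(t/2)$ in $X$.*
- **(S4)** *If $x\in X$ and $1\ne\nu\in N$, a geodesic $[x,\nu x]$ passes through the apex over some $Y$, entering and leaving the cone at points $y_1,y_2$, such that some $1\ne\sigma\in N_Y$ satisfies*
$$d(x,\sigma\nu x)\le d(x,\nu x)-\delta_1,\qquad d_X(y_1,\sigma y_2)\le\pi\sinh\rho .$$

Statement (S4) is the Greendlinger lemma of [DGO], expressed in the metric of the cone.

Call a family of subgroups *$q$-separated* if they are $q$-quasiconvex and each coset projects to every other coset in a set of diameter at most $q$. In a good group, an element stabilizing two such cosets has $\tau=0$ and so is torsion.

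**Lemma 2.5 (filling).** *Let $(G,S)$ be $(\delta,D,\varepsilon)$-good and let $\{H_i\}$ be $q$-separated. Let $\bar H_i=H_i/N_i$ have exponent $n$. Fix $L\ge2$, and suppose that no $N_i$ has a nontrivial element of length at most $C(\delta,q,L)$. Assume also:*

**(M)** *If nontrivial $h,h'\in H_i$ are congruent modulo $N_i$, and each stabilizes a second coset, then they are conjugate by an element of $N_i$.*

*Put $\bar G=G/\langle\!\langle N_i\rangle\!\rangle$ and $\bar S=S\cup\bigcup\bar H_i$. Then, with $C_1=C(\delta,q)$ independent of $L$:*

- **(a)** *The $\bar H_i$ embed, and $(\bar G,\bar S)$ is $(C_1,C_1D,\varepsilon/C_1)$-good. If $\tau(\bar g)<1/C_1$, then $\bar g$ is conjugate into some $\bar H_i$ or has a lift $g$ with $\tau(g)\le C_1\tau(\bar g)$.*
- **(b)** *Every relation of length at most $L$ in $\bar S$ lifts. That is, it becomes a relation of $G$ when its $\bar H_i$-letters are replaced by suitable preimages in $H_i$.*
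- **(c)** *If $\bar g\ne1$ stabilizes two distinct cosets of the $\bar H_i$, then some lift of $\bar g$ stabilizes lifts of both.*
- **(d)** *Let $g\ne1$ be torsion and stabilize no coset. Then $\bar g$ is nontrivial and stabilizes no coset. Every element conjugating $\bar g$ to the image of a torsion element $g'$ lifts to one conjugating $g$ to $g'$.*
- **(e)** *A relation of length $l$ has area at most $C_1l$ over these relators: the relations of $G$ of length at most $C_1$, the equalities between elements of $H_i$ and $S$-words of length at most $C_1$, and the multiplication tables of the $\bar H_i$.*

Condition (M) is vacuous for a malnormal family.

*Proof.* Rescale the Cayley graph by a factor depending on $\delta,q$ to obtain $X$, and attach a cone to a neighbourhood of each coset. By quasiconvexity, an element of $N_i$ with small displacement is conjugate in $H_i$ to a short element. So the theorem applies. The space $\bar X$ is uniformly quasi-isometric to the Cayley graph of $(\bar G,\bar S)$, and we work in $\bar X$.

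*Lifting along geodesics.* Put $r=10^4\delta_1$. Suppose $\bar g\ne1$ moves every point of a geodesic at most $r$. A *deep visit* is a maximal subsegment in an open cone that reaches depth $10r$. By (S2), each stretch between deep visits lifts to $\dot X$, together with a unique lift $g$ moving it at most $r$. This lift preserves the cones of the adjacent deep visits.

Distinct deep visits use distinct cones, because the distance to an apex is quasiconvex. So at a deep visit that is neither first nor last, the lifts on its two sides satisfy the hypothesis of (M). Rotating the remaining path by a suitable element of $N_Y$ makes these lifts equal. Thus the whole part between the first and last deep visits lifts with a single $g$. This proves (c).

If there are at least two deep visits, this $g$ is torsion. By (S3) and (G2), that part then has length at most $C_1D$. The stretch before the first deep visit also has length at most $C_1D$. Indeed, the distance from its initial point to the relevant $Y$ is at least its length minus $C_1$, while its lift $g\in\operatorname{Stab}Y$ is torsion or has an axis near $Y$. The final stretch is treated in the same way. Hence a geodesic as above of length greater than $C_1D$ has no deep visit, and lifts entirely.

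*(a)* Let $j\tau(\bar g)\le\delta_1$, and take a point moved at most $C\delta_1$ by $\bar g,\dots,\bar g^j$. If it is deep in a cone, $\bar g$ fixes the apex. Otherwise the local lifts of these powers are the powers of one lift $g$, by (S2). Then $j\tau(g)\le C_1$ by (S3). This proves the assertion about $\tau$, and (G1).

Condition (G3) follows by lifting a long common geodesic. For torsion $\bar g$, condition (G2) follows by lifting a geodesic that starts at the point just chosen, for large $j$. For loxodromic $\bar g$ there are no deep visits, so a tripod that it moves little lifts together with $\bar g$. By (S3), the lift projects to a uniformly quasi-isometric tripod in $X$, whose legs are bounded by (G2).

*(d)* The element $g$ almost fixes a point $x\in X$, so $\bar g\ne1$ by (S2). A geodesic starting at $\bar x$ and moved little by $\bar g$ has no deep visit, so it lifts together with $g$. In particular it cannot end at an apex. Suppose $\bar g=\bar u\bar g'\bar u^{-1}$ and $g'$ almost fixes $x'$. Then $[\bar x,\bar u\bar x']$ lifts to a path ending at $ux'$ for some lift $u$. Uniqueness of local lifts gives $g=ug'u^{-1}$.

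*(b)* A choice of preimages gives a path in $\dot X$ from the base point $x$ to $\nu x$, with $\nu\in N$, in which each $H_i$-letter passes through an apex. Choose the preimages so that $d(x,\nu x)$ is within $\delta_1/2$ of its infimum. Suppose $\nu\ne1$, and apply (S4).

If the path meets the apex, rotating its tail by $\sigma$ changes one preimage and contradicts our choice. Otherwise the path avoids the open cone. Outside that cone, the entry point of a geodesic to the apex is a coarsely Lipschitz function of its starting point, by (S1) and (S3). Hence $d_X(y_1,y_2)\le C_1L$. So $\sigma$ moves $y_2$ at most $C_1L+\pi\sinh\rho$, contrary to the hypothesis on $N_i$.

*(e)* Fill the loop in $\bar X$ by at most $C_1l$ triangles of diameter at most $C\delta_1$. Send vertices deep in a cone to its apex, and other vertices to nearby group elements. A triangle with no deep vertex lifts to a relation of bounded length. A triangle with a deep vertex lies in one cone. These triangles give relators of the other two kinds. ∎

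### Burnside quotients

The next two statements adapt the induction of [DG] and [C].

**Lemma 2.6.** *Let $(G,S)$ be $(\delta,D,\varepsilon)$-good and $0<\eta\le1$. Let the $H_i=\langle h_i\rangle$ represent the conjugacy classes of maximal infinite cyclic subgroups with $\tau(h_i)\le\eta$, chosen with axes within $C\delta$ of $1$. If $n\varepsilon\ge C(\delta,D,L)$, then Lemma 2.5 applies with $N_i=\langle h_i^n\rangle$. The quotient is $(C_2,C_2,\eta/C_2)$-good, where $C_2=C(\delta,D)$.*

*Proof.* By Lemma 2.2, the family is malnormal and $C(\delta,D)$-separated. Every element with $\tau\le\eta$ becomes torsion. Apply Lemma 2.5(a). ∎

**Corollary 2.7.** *Let $(G,S)$ be $R$-good and $n\ge C(R,L)$.*

- **(a)** *The map $G\to G/G^n$ kills no nontrivial element of length at most $L$.*
- **(b)** *Conjugators between images of nontrivial torsion elements lift to conjugators in $G$.*
- **(c)** *An element of $G^n$ of length $l$ is a product of at most $a(l)$ $n$th powers of elements of length at most $a(l)$. Here $a$ is a computable function depending only on $R,n$.*

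*Proof.* Replace $S$ by $S^\mu$ with $\mu=\lceil\delta+D\rceil\ge2$. By (1), this makes $\delta,D$ absolute. Lemma 2.6 with $\eta=1$ then gives a $C$-good quotient. Iterating, we obtain $(G_i,S_i)$ with $S_{i+1}\supseteq S_i^2$. Every element eventually has $\tau<1/C$ and so becomes torsion. The limit is therefore $G/G^n$.

Parts (a) and (b) follow from Lemma 2.5(b,d). An element of length $l$ lies in $S_i$ for $i=\lceil\log_2l\rceil$. If it dies in the limit, it is thus already trivial in $G_i$. Applying Lemma 2.5(e) $i$ times gives (c). ∎

## 3. Fineness and generic relations

**Definition 3.1.** Let $P_0,A_i\le P$ and $J_i\le P_0\cap A_i$. Form the star of groups with centre $P_0$, leaves $A_i$ and edge groups $J_i$. We call $(P;A_i)$ *$k$-fine over* $(P_0;J_i)$ if the natural map from this star to $P$ kills no nontrivial element with at most $k$ letters from the leaves.

Thus $1$-fineness means $P_0\cap A_i=J_i$. Fineness persists when $P_0$ or the $A_i$ are replaced by subgroups containing the edge groups. By normal forms it is also transitive: if $(P;K)$ is $k$-fine over $(P_0;K_0)$, and $(K;A_i)$ is $k$-fine over $(K_0;J_i)$, then $(P;A_i)$ is $k$-fine over $(P_0;J_i)$.

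Lemma 2.4 and Corollary 2.7(a) immediately give the following.

**Lemma 3.2.** *Let $\Gamma$ be a star of groups of exponent $n\ge C(k)$, whose edge groups form a malnormal family in the centre. Then the vertex groups embed in $\Gamma/\Gamma^n$, and this group, with its leaves, is $k$-fine over the centre.*

**Burnside axioms.** Let $\Pi$ be obtained from a free product of groups $G_i$ of exponent $n$ by imposing either finitely many relators or the amalgamations of a star. Suppose $\Pi$ is good for a set of words of bounded length that contains the $G_i$, and suppose we have a computable bound on its Dehn function.

By Corollary 2.7(c), the group $\Pi/\Pi^n$ satisfies the following recursive list of first-order sentences, for a computable function $a$.

- It has exponent $n$, contains the $G_i$, and satisfies the relations of $\Pi$.
- Each relation of length $l$ in $\bigcup G_i$ is, in the free product, a product of at most $a(l)$ conjugates of relators and $n$th powers, all of syllable length at most $a(l)$.

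We call these its *Burnside axioms*. In any model of them, the subgroup generated by the $G_i$ is again the Burnside quotient of the corresponding group $\Pi$.

From now on put $B=B(4,m)$.

**Lemma 3.3.** *Let $m\ge C(k)$. Given finitely many nontrivial elements of $B*F(Z)$, each with at most $k$ letters from $Z^{\pm1}$, one can compute a retraction to $B$ that kills none of them.*

*Proof.* By substituting the letters one at a time, we may assume $Z=\{z\}$. By (E1) it suffices to prove that a retraction exists.

The group $B$ is the Burnside quotient of $B'*B''$, where $B'\cong B''\cong B(2,m)$. By the Burnside axioms and Lemma 3.2, a nonprincipal ultrapower of $(B;B',B'')$ is $4k$-fine over $(B;B',B'')$.

Take nonstandard elements $b',b''$ of the two factors and put $z=(b'b'')^2$. Consider a reduced word in $B*\langle z\rangle$ as an element of the star of groups. Since $B'\cap B''=1$, each occurrence of $z^{\pm1}$ loses at most one syllable at each end. So the word is nontrivial in the star, and hence in the ultrapower. Apply Łoś's theorem. ∎

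By Corollary 2.7(a), the four generators of $B$ satisfy no short relation either. So we can add any finite number of elements to them without creating a relation of length at most $k$.

### Gadgets

A *gadget* over $G$ is a finite graph with oriented, properly coloured edges. Its vertices are *new* or *old*. An old vertex $u$ has a label $g_u\in G$, has degree one, and is adjacent to a new vertex.

Let $V$ be the set of new vertices. Put $\Gamma=G*F(V)$, and write $g_v$ for the free generator corresponding to $v\in V$. To an edge $e$ from $u$ to $v$ assign the *letter* $z_e=g_u^{-1}g_v$.

Let $I$ consist of one or two colours. Let $P\le G$ contain $g_u^{-1}g_{u'}$ whenever old vertices $u,u'$ are joined by an $I$-coloured path. Put
$$P^+=\langle P,\ z_e:\ e\text{ has colour in }I\rangle .$$
The *face relations* say that the product of the letters along an $I$-coloured cycle is $1$, and that the product along an $I$-coloured path between old vertices $u,u'$ is $g_u^{-1}g_{u'}$.

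Let $T$ be the tree whose vertices are the cosets $\gamma G$ and the *junctions* $[\gamma]$, for $\gamma\in\Gamma$. The junction $[\gamma]$ is adjacent to $\gamma G$ and to every $\gamma g_vG$.

Choose a base vertex in each $I$-component, old if possible. The elements $g_{\rm base}^{-1}g_v$, for $v$ new and not a base, are part of a basis of $\Gamma$ over $G$. Normal forms in this basis give the following facts.

- The group $P^+$ is the free product of $P$ and a free group. It is presented over $P$ by the letters and the face relations, and $P^+\cap G=P$.
- The $G$-cosets meeting a coset of $P^+$ span a subtree of $T$. Only cosets $g_vP^+$ have subtrees passing through $[1]$.
- The coset $g_vP^+$ meets $G$ exactly when the $I$-component of $v$ has an old vertex. It meets $g_{v'}G$ exactly when $v,v'$ are $I$-connected after old vertices with equal cosets $g_uP$ are identified.

**Lemma 3.4.** *Let $(G,S)$ be $R$-good, with all labels in $S$. Let $\{A_a\}$ be a malnormal $R$-separated family, with one member for each colour. Assume:*

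**(∗)** *At most one $G$-coset meets both of two distinct cosets of the groups $A_a^+$.*

*Then $(\Gamma,S\cup V^{\pm1})$ is $C(R)$-good, and $\{A_a^+\}$ is malnormal and $C(R)$-separated. So Lemma 2.5 applies to any quotients $\bar A_a$ of the $A_a^+$ that have exponent $n$ and kill no short nontrivial element.*

*Proof.* Goodness follows from Lemma 2.4. A coset of $A_a^+$ meets each $G$-coset of its subtree in one $A_a$-coset, and consecutive such cosets are a bounded distance apart. This gives quasiconvexity.

By (∗), the projection of one coset to another is bounded, or lies near the projection between two cosets of the original family in a single $G$-coset. A nontrivial element stabilizing both fixes this $G$-coset, since edges and junctions of $T$ have trivial stabilizers. That contradicts malnormality in $G$. ∎

Call a two-coloured gadget *standard* if every component is a path with an old end, and every path with two old ends has at least four edges. The facts above show that standard gadgets satisfy (∗). For such a gadget, $\Gamma$ is presented over $G$ by the letters and the face relations.

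## 4. A fine embedding theorem

From now on $n=m^5$. A homomorphism from a finitely generated group is *certified* if it factors through a finitely presented group. If $K\le P$ is certified and $P$ is finitely generated, then finitely many relations of $P$ imply all relations of $K$.

**Proposition 4.1.** *Let $m\ge C(k)$ be odd. There is a recursively enumerable universal theory $\Theta$ of pairs of groups $K\le P$, with eight constants in $K$ and finitely many further constants in $P$, with these properties.*

- **(a)** *In every model, $P$ has exponent $n$ and $K$ is malnormal. If $J\le K$ contains the constants of $K$, then $(P;K)$ is $k$-fine over $(P_J;J)$, where $P_J$ is generated by $J$ and all constants.*
- **(b)** *Every recursively presented group $K=\langle x_1,\dots,x_8\rangle$ of exponent $m$ has a certified embedding in a group $P$, generated by the constants, with $(P,K)\models\Theta$. The group $P$ also contains a certified copy of $E$.*

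*Proof.* It suffices to find such a theory in a larger language and of arbitrary quantifier complexity. The models of its universal consequences are the substructures of its models, and (a) passes to substructures. We first obtain $1$-fineness without malnormality, and then improve it.

**Step 1: a $1$-fine embedding.** By (E2) and (E3), fix an embedding $\iota:K\to E\le U$. Let $P$ be the group of permutations of $U\times K^3=\{(u,f,s,t)\}$ generated by $U$, acting on $u$ by left multiplication, and by the following maps.

| Map | Action | Condition |
|---|---|---|
| $f_i$ | $f\mapsto x_if$ | always |
| $a_i$ | $s\mapsto x_is$ | $u=\iota(f)$ |
| $b$ | $s\mapsto fs$ | $u=\iota(f)$ |
| $c$ | $t\mapsto st$ | $u=1$ |
| $x\in K$ | $t\mapsto xt$ | $u=1$ and $f=1$ |

Each map fixes the points where its condition fails. The action is triangular, so $P$ has exponent $m^3\cdot m\cdot m=n$. With $d_i=\iota(x_i)f_i$, one checks that
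$$[f_i,U]=[f_i,c]=[b,c]=[d_i,a_j]=[x_i,a_j]=1,$$
$$d_i^{-1}bd_i=a_ib,\qquad ca_ic^{-1}=a_ix_i .$$
These relations are modelled on those of [I1]. Together with the relations of $\tilde U$, they certify $K$. Indeed, let $w$ be a relation of $K$. Then $w(d)=w(f)$, so $w(a)=w(f)^{-1}bw(f)b^{-1}$ commutes with $c$. But $cw(a)c^{-1}=w(a)w(x)$, so $w(x)=1$.

The exponents and the displayed action are first-order properties. In any model, $P_J$ preserves $U\times J^3$, so $P_J\cap K=J$.

**Step 2: a Rips construction** (compare [R]). Let $K$ be any group of exponent $m$ with eight marked elements $x_i$, and let $K'$ be a copy of it. Consider the elements
$$x_i^{\pm1}yx_i^{\mp1}\quad\text{and}\quad x_i'x_i^{-1}$$
of $K*K'*F_4*F_4$, where $y$ runs through the eight free generators. For each such element $s$, take a path of length $4$ with ends labelled $1$ and $s$. This is a standard gadget, whose two colours correspond to the two factors $F_4$.

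By Lemma 3.3, map the two groups $F_4^+$ onto copies $B_1,B_2$ of $B$ without killing a short nontrivial element. Lemma 3.4 gives a $C$-good group
$$\Pi=\langle K*K'*B_1*B_2\mid s=z_{s,1}z_{s,2}z_{s,3}z_{s,4}\rangle .$$
Put $W=W(K)=\Pi/\Pi^m$. By Lemma 2.5(c,d) and Corollary 2.7, the four factors form a malnormal family in $W$.

There is a retraction $\theta:W\to K$ that identifies $K'$ with $K$ and kills $B_1,B_2$. Put $N=\ker\theta$. If the $x_i$ generate $K$, then $N=\langle B_1,B_2\rangle$, so $N$ has eight generators.

As axioms take the Burnside axioms, malnormality, the properties of $\theta$, and the statement that the constants of each $B_i$ generate a copy of $B$. In a model, let $W_J$ be generated by $J$, its copy $J'$ and the constants. The subgroup generated by the four factors has the same presentation as the Burnside quotient of the star with centre $W(J)$ and these factors as leaves. By Lemma 3.2,
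$$(W;K,K')\text{ is }2k\text{-fine over }(W_J;J,J'),\qquad \theta(W_J)=J.\tag{2}$$

**Step 3: amalgams.** Let $\Gamma$ be a star of groups of exponent $n$, with centre $Q$, leaves $P_i$ and edge groups $X_i$. Let $\Gamma_0$ be generated by subgroups $Q_0$ and $P_{i,0}$ that meet $X_i$ in the same subgroup $X_{i,0}$. Assume one of the following.

- The family $\{X_i\}$ is malnormal in $Q$, and $(Q;X_i)$ is $2$-fine over $(Q_0;X_{i,0})$.
- Each $X_i$ is malnormal in $P_i$, and $(P_i;X_i)$ is $2$-fine over $(P_{i,0};X_{i,0})$.

We claim that relations of bounded length in $\Gamma/\Gamma^n$, with letters from the vertex groups and from the image of $\Gamma_0$, lift to $\Gamma$.

Both $\Gamma$ and $\Gamma_0$ are $C$-good by Lemma 2.4. Let $T_0$ be the subtree belonging to $\Gamma_0$. Suppose $T_0$ and $gT_0$ share two edges at a vertex where $2$-fineness holds. After multiplying $g$ on both sides by elements of $\Gamma_0$, we have $g\in X_i$ and $gqX_j=q'X_j$. Here $q,q'$ lie in the smaller vertex group and $qX_j\ne X_i$. Fineness forces $g\in X_{i,0}$. Hence $\Gamma_0$ is $C$-separated.

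Apply Lemma 2.5 to $\Gamma_0$ and its subgroup $\Gamma_0^n$. Its remaining hypotheses follow from Corollary 2.7(a,b) for $\Gamma_0$. Then apply Corollary 2.7(a) to the quotient. This proves the claim.

Now let $K\le Q$ and $J=K\cap Q_0$, and assume:

- $(Q;K)$ is $l$-fine over $(Q_0;J)$;
- no element of $Q_0(K\setminus J)Q_0$ lies in any $X_i$.

Consider a nontrivial element of $\Gamma_0*_JK$ that has at most $l$ letters from $K$ and dies in $\Gamma$. Reduce it cyclically in the star with centre $Q_0*_JK$ and leaves $P_{i,0}$. It then defines a nonconstant closed path in the tree of $\Gamma$. This path can backtrack only at a central syllable $r\in X_i\setminus X_{i,0}$, and each such syllable uses at least two letters from $K$. We draw two conclusions.

1. The path backtracks at least twice, so the element has at least four letters from $K$.
2. If every leaf is $j$-fine, the element has at least $2j$ letters from $K$.

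For the second, root the path at a central vertex and choose a vertex of leaf type farthest from the root. There the path reads $p_1r_1\cdots r_{t-1}p_t\in X_i$, with every $p_s\in P_{i,0}\setminus X_{i,0}$ and every $r_s$ as above. Fineness gives $t>j$.

By the claim, fineness of $K$ in $\Gamma$ passes to $P=\Gamma/\Gamma^n$. This argument is valid in every model of the Burnside axioms. If $K$ is malnormal in $Q$ and meets every conjugate of every $X_i$ trivially, then $K$ is malnormal in $\Gamma$. By Corollary 2.7(b) it is then malnormal in $P$, and we add this as an axiom.

**Step 4: a malnormal $2$-fine embedding.** Put
$$Q=\{(w_1,w_2)\in W^2:\theta(w_1)=\theta(w_2)\},\qquad Q_0=Q\cap W_J^2 .$$
Choosing $K$ or $K'$ in each coordinate gives four complements to $N\times N$. Call them $K=X_{00},X_{10},X_{01},X_{11}$. Looking at each coordinate and using (2), we see that they form a malnormal $2$-fine family. Attach a leaf from Step 1 to each of $X_{10},X_{01},X_{11}$. By Step 3, $K$ is malnormal and $2$-fine in the resulting group $P$.

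This embedding is certified. Finitely many relations say that the two copies of $N$ commute and are normalized by $K$. Finitely many more say that the generators of the three attached complements are $\alpha_ix_i$, $\beta_ix_i$ and $\alpha_i\beta_ix_i$, with $\alpha_i$ in the first copy of $N$ and $\beta_i$ in the second. They imply that any word $w$ has values $\alpha w(x)$, $\beta w(x)$ and $\alpha\beta w(x)$ in these complements, for some $\alpha,\beta$. If all three values are trivial, then $w(x)=1$.

**Step 5: from $j$-fine to $(2j-1)$-fine, for $2\le j<k$.** Take $Q=W$ and $Q_0=W_J$. Attach malnormal $j$-fine leaves along $N$ and $K'$. By (2), Step 3 applies and gives malnormality and $(2j-1)$-fineness.

If $K$ is recursively presented and generated by the $x_i$, then $N$ is recursively presented too. The group $W=N\rtimes K'$ is finitely presented relative to the certified groups $N$ and $K'$. So $W$, and hence $K$, is certified.

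Finitely many repetitions of Step 5 finish the proof. ∎

## 5. Triangles of groups

Let $\{a,b,c\}=\{1,2,3\}$. A *triangle* $M$ consists of groups $A_1,A_2,A_3,P_1,P_2,P_3$ of exponent $n$, with $\{A_a,A_b\}$ a malnormal family in $P_c$. An extension $M\le M'$ is *fine* if each $(P_c';A_a',A_b')$ is $k$-fine over $(P_c;A_a,A_b)$. The number $k$ will be fixed in Section 7. Write $P(M)=\bigcup P_c$.

For a finite set of words $\Sigma$, let $G_\Sigma(M)$ be the quotient of $P_1*P_2*P_3$ that identifies the two copies of each $A_a$ and kills $\Sigma$. Its *coset graph* has vertices $gP_c$, and an edge $gA_c$ joining $gP_a$ to $gP_b$.

**Definition 5.1.** A *realization* of $M$ is a marked group $(G_\Sigma(M),S)$, with $P(M)\subseteq S\subseteq P(M)^l$ for some $l$, such that:

- **(R1)** The $P_c$ embed, and $P_a\cap P_b=A_c$.
- **(R2)** A nontrivial element fixing two vertices of the coset graph fixes an edge joining them.
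- **(R3)** Trivial words of any given length in $P(M)$ have bounded area. The relators are $\Sigma$, the identifications and the multiplication tables.

It has *finite type* if $S=\Phi\cup P(M)$ with $\Phi$ finite.

By (R1), the coset graph has no multiple edges. By (R2) and malnormality, a nontrivial element fixes at most two vertices and at most one edge.

**Lemma 5.2.** *Let $G$ be a realization of $M$, and let $M\le M'$. Let $G$ map to a good group $\Gamma$ that contains the groups $A_a'$ and $P_c$ compatibly. Put $H_c=\langle P_c,A_a',A_b'\rangle\le\Gamma$. Assume:*

1. *The family $\{H_c\}$ is $q$-separated, and $H_a\cap H_b=A_c'$.*
2. *The natural maps $H_c\to P_c'$ exist and kill no short nontrivial element.*
3. *The family $\{A_a'\}$ is malnormal in $\Gamma$. Every torsion element of $H_c$ is conjugate in $H_c$ into $P_c$, $A_a'$ or $A_b'$.*
4. *If $g\in P_c$ fixes no edge of the coset graph of $G$, then $g$ is conjugate into no $A_a'$. Every element of $\Gamma$ conjugating $g$ into some $P_{c'}$ comes from an element of $G$ that does so.*

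*Then Lemma 2.5 applies to the images $\bar P_c$ of the $H_c$ in $P_c'$. The quotient satisfies (R1) and (R2) for the triangle $(A_a',\bar P_c)$.*

*Proof.* Let $h\ne1$ stabilize two distinct cosets of the $H_c$, so $h$ is torsion. We show that each of the two cosets contains an $A'$-coset stabilized by $h$. By (3), we need only consider the case where the coset is $H_c$ and $h\in P_c$.

If $h$ fixes an edge of the coset graph of $G$, that edge is incident with $P_c$, and we are done. Otherwise (3) and (4) show that the other coset is $uH_{c'}$, with $u\in G$ and $h$ fixing $uP_{c'}$. This contradicts (R2).

By malnormality, the two $A'$-cosets coincide. Condition (M) now follows from malnormality of $\{A_a',A_b'\}$ in $P_c'$. Lemma 2.5(a,b) gives (R1), and Lemma 2.5(c) gives (R2). ∎

The linear dependence on $\delta$ and $D$ in the next statement is essential.

**Proposition 5.3 (enlargement).** *Let $(G_\Sigma(M),S)$ be a $(\delta,D,\varepsilon)$-good realization. Let $M\le M'$ be fine, with $k\ge C(\delta)$. Then $(G_\Sigma(M'),S\cup P(M'))$ is a $(C\delta,C(\delta)D,\varepsilon/C(\delta))$-good realization. Its elements of infinite order with $\tau<1/C(\delta)$ are conjugate into the image of $G_\Sigma(M)$.*

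*Proof.* Let $\Gamma$ be the star with centre $G=G_\Sigma(M)$, leaves $A_a'$ and edge groups $A_a$. It is good by Lemma 2.4, and
$$H_c=A_a'*_{A_a}P_c*_{A_b}A_b' .$$
The coset graph has no multiple edges, so the subtrees of two distinct $H$-cosets share at most one vertex of leaf type. Each $H$-coset meets a $G$-coset in a set of diameter at most $1$. This gives hypothesis (1) of Lemma 5.2. Fineness gives (2), and the action on the tree gives (3) and (4). Let $\bar G$ be the resulting quotient. It is $(C(\delta),C(\delta)D,\varepsilon/C(\delta))$-good.

We improve its hyperbolicity constant. The Cayley graph of $(\Gamma,S\cup\bigcup H_c)$ is uniformly quasi-isometric to a tree-like union of copies of $\operatorname{Cay}(G,S)$. Each copy has a cone point over every $P_c$-coset, and the copies are glued along pairs of cone points at distance $1$. So this graph is $C\delta$-hyperbolic. By Lemma 2.5(b), geodesic hexagons of perimeter at most $C(\delta)$ in $\bar G$ lift to it. As in Lemma 2.3, $\bar G$ is $C\delta$-hyperbolic.

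Finally, $G_\Sigma(M')$ is the star with centre $\bar G$, leaves $P_c'$ and edge groups $\bar P_c$. A nontrivial element cannot fix a path of length $4$ whose ends have leaf type. Otherwise (R2) for $\bar G$ would give two fixed edges of the coset graph at the middle vertex, contradicting malnormality in $P_c'$.

So Lemma 2.4 applies, and (R1) and (R2) persist. Normal forms and Lemma 2.5(e) give (R3). The last assertion follows from Lemmas 2.4 and 2.5(a). ∎

**Lemma 5.4 (certificates).** *Fix $R$ and finitely many constants in the language of triangles. There is a recursively enumerable list of first-order sentences, called certificates, each attached to finite sets $\Sigma,\Phi$ of words in the constants, such that:*

- *if $(G_\Sigma(M),\Phi\cup P(M))$ is an $R$-good realization, then $M$ satisfies a certificate attached to $\Sigma,\Phi$;*
- *if $M$ satisfies such a certificate, this marked group is a $C(R)$-good realization.*

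*Proof.* For words of a given length, having area at most $a$ is a first-order condition, since there are finitely many shapes of diagram.

For each $\kappa$, form a sentence that first asserts the hypothesis of (E4). This implies a linear Dehn function with constant $\kappa'$, and hence $\delta'$-hyperbolicity for a computable $\delta'$. It also makes triviality of words of bounded length first-order. The sentence then asserts the conditions of Lemma 2.3, condition (R1), and condition (R2) for vertices at distance at most $C(R)$ in the word metric. By (G2), no nontrivial element fixes two more distant vertices.

Conversely, hyperbolicity and (R3) give a linear Dehn function. So an $R$-good realization satisfies one of these sentences. ∎

Write $M^*$ for a nonprincipal ultrapower of $M$ over $\mathbb N$.

**Proposition 5.5 (restoring the constants).** *There is an absolute constant $R_0$ with the following property. Let $k,n\ge C(R)$. Let $M$ be a finitely generated triangle with $M\le M^*$ fine. Suppose $M$ has an $R$-good realization of finite type, with relators $\Sigma$.*

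*Then, for every word $w$, the triangle $M$ has an $R_0$-good realization of finite type whose relators include $\Sigma$ and $w^n$, and whose generating set contains all prefixes of $w^n$.*

*Proof.* Let the realization be $(G,\Phi\cup P(M))$, where $\Phi$ contains generators of all six groups. We use two operations.

**First operation: enlarge $\Phi$ so that $\delta$ and $D$ become absolute.**

For every $l$ there is $f(l)\ge2l$ with the following property. Consider a relation $p_0a_1p_1\cdots a_jp_j=1$ in $P_c$, with $1\le j\le k$ and the $a_i$ in edge groups. Suppose the $p_i$ have word length at most $l$, and no inner $p_i$ lies in an edge group containing both its neighbours. Then some $a_i$ has word length at most $f(l)$ in its edge group. Indeed, otherwise counterexamples with the same $p_i$ and increasingly long $a_i$ would contradict fineness of $M\le M^*$. We take $f$ increasing.

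Let $r$ be an integer to be chosen. Take nonstandard integers $l_1,\dots,l_r$, each larger than all finite iterates of $f$ on the preceding one. Put $M_0=M$ and $M_r=M^*$. For $0<j<r$, let $M_j$ consist of the elements of $M^*$ whose word length is at most some finite iterate of $f$ on $l_j$. By Łoś's theorem, $M_j\le M^*$ is fine. Hence so is $M_j\le M_{j+1}$.

For an integer $\mu\ge2$, define generating sets of the groups $G_\Sigma(M_j)$ by
$$S_0=\Phi\cup P(M),\qquad S_{j+1}=S_j^\mu\cup P(M_{j+1}).$$
By (1) and Proposition 5.3, these are good realizations with constants
$$\delta_{j+1}=C_0(1+\delta_j/\mu),\qquad D_{j+1}=\psi(\delta_{j+1})\big(1+(D_j+\delta_j)/\mu\big).$$
Here $C_0$ is absolute and $\psi$ is a fixed increasing function. Choose $\mu\ge2\max(C_0,\psi(3C_0))$, an absolute constant. For a suitable $r=C(R)$, the constants $\delta_r,D_r$ are bounded absolutely, and $\varepsilon_r\ge1/C(R)$.

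The set $S_r$ is not internal, so we approximate it. Let $\Omega_j$ be the union of the balls of radius $l_j$ in the $P_c^*$. Put
$$S_0'=\Phi\cup\Omega_1,\qquad S_j'=(S_{j-1}')^\mu\cup\Omega_{j+1}\quad(0<j<r),\qquad S_r'=(S_{r-1}')^\mu\cup P(M^*).$$
By induction, $S_j\subseteq S_j'\subseteq S_{j+1}$ for $j<r$. Hence $S_r\subseteq S_r'\subseteq S_r^\mu$. So $S_r'$ also gives absolute $\delta$ and $D$.

By (R3), $G_\Sigma(M^*)$ embeds in the ultrapower of $G$. There $S_r'$ is the ultraproduct of sets $\Phi_i\cup P(M)$, where $\Phi_i$ is finite and $\Phi^2\subseteq\Phi_i\subseteq S_0^{\mu^r}$. The corresponding Cayley graphs of $G$ are uniformly hyperbolic. By Lemma 2.3 and Łoś's theorem, one of them is good with absolute $\delta,D$ and with $\varepsilon\ge1/C(R)$.

**Second operation: add finitely many $n$th powers so that $\varepsilon$ becomes absolute.**

Now $\delta$ and $D$ are absolute. For a small absolute $\eta$, the group $G$ has only finitely many conjugacy classes with $0<\tau\le\eta$. Otherwise, take representatives of infinitely many such classes, with axes near $1$. They define an element of $G_\Sigma(M^*)$ of infinite order with $\tau\le\eta$. By Proposition 5.3 it is conjugate into $G$. So infinitely many of the representatives are conjugate, a contradiction.

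Apply Lemma 2.6 with this $\eta$. It adds finitely many relators and generators, and the result is $R_0$-good for an absolute $R_0$. Lemma 2.5(b,d,e) preserves (R1)–(R3).

Repeat the two operations. After $j$ rounds the generating set contains $\Phi^{2^j}$. For large $j$ it contains every prefix of $w^n$, and $\tau(w)<1/R_0$. Then $w^n=1$, and we add it to the relators. ∎

## 6. Attaching discs

Consider a finite disjoint union of triangulated discs, in which every triangle has vertices of types $1,2,3$. Let $\partial$ be a union of boundary edges. We call this *admissible* if:

- each triangle meets $\partial$ in nothing, one vertex, or one edge;
- no vertex outside $\partial$ is adjacent to two vertices of $\partial$ of the same type.

Its dual gadget has a new vertex for each triangle and an old vertex for each edge of $\partial$. A dual edge has colour $c$ if it crosses an edge whose ends have types $a,b$. We need two examples.

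**The strip for $p\in P_c$.** Take the triangles $y_iy_{i+1}y_{i+2}$ for $0\le i\le7$, where $y_i$ has type $i$ modulo $3$. Let $\partial$ consist of $y_0y_1$ and $y_8y_9$, labelled $1$ and $p$. There are no face relations. The letters satisfy the *strip relation* $p=z_1\cdots z_9$.

**The disc for a relation $s_1\cdots s_{2l}=1$.** Here $l\ge2$, each $s_j$ is $1$ or a generator of an edge group or its inverse, and $s_j$ lies in $P_1$ for odd $j$ and in $P_2$ for even $j$. Take the triangles
$$v_jv_{j+1}t_j,\qquad v_jt_{j-1}y_j,\qquad v_jy_jt_j,\qquad y_jt_jy_{j+1},\qquad y_jy_{j+1}o\qquad(j\bmod 2l).$$
The vertex $v_j$ has type $1$ for odd $j$ and type $2$ for even $j$, and $y_j$ has the other of these two types. The vertices $t_j$ and $o$ have type $3$. Let $\partial$ be the whole boundary, and label $v_jv_{j+1}$ by $s_1\cdots s_j$.

Each vertex of type $c$ gives a face relation in letters of colours $a,b$. At $v_j$, a product of five letters equals $s_j$. At an interior vertex, a product of at least four letters equals $1$. These faces form a van Kampen diagram, so **the face relations imply $s_1\cdots s_{2l}=1$**.

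Over a realization $G$, define $A_a^+$ using the colour $a$, and $P_c^+$ using the colours $a,b$. Cut each two-coloured cycle at a vertex, and declare suitable ends of paths to be old. This exhibits $P_c^+$ as the group $\Gamma$ of a standard gadget over $P_c$, with labels $1$ and $s_j$. We call it the *link gadget* of type $c$. Let $Z_c$ consist of $P_c$ and the products of letters along $\{a,b\}$-coloured paths.

**Proposition 6.1.** *Let $(G,S)$ be an $R$-good realization of $M$, and let $k\ge C(R)$. Take finitely many strips, or the disc for a relation of $G$, with labels in $S$. Let $\bar M\ge M$ be a triangle generated by $M$ and elements $z_e\in\bar A_a$, where $a$ is the colour of $e$, that satisfy the face relations. Assume:*

- **(T1)** *The map $A_a^+\to\bar A_a$ kills no nontrivial element with at most $k$ letters $z_e^{\pm1}$.*
- **(T2)** *Every relation of $\bar P_c$ of length at most $k$ in $Z_c\cup\bar A_a\cup\bar A_b$ lifts to $P_c^+$.*

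*Then $\bar M$ has a $C(R)$-good realization with generating set $S\cup V^{\pm1}\cup P(\bar M)$. Its relators include the old ones and the strip relations.*

*Proof.* **The free extension.** Put $\Gamma=G*F(V)$. Glue the triangulation to the coset graph of $G$ along $\partial$, and call the coset graph and the triangles *pieces*. The pieces correspond to the $G$-cosets adjacent to the junction $[1]$. By Section 3, the cosets of the $P_c^+$ and $A_a^+$ that meet two of these $G$-cosets correspond to the vertices and edges common to the two pieces.

By admissibility and (R1), two pieces meet in nothing, one vertex, or one edge. Hence (∗) holds. Moreover, suppose the subtree of a $P^+$-coset shares more than one $G$-coset with the subtree of another $P^+$- or $A^+$-coset. Then all the shared $G$-cosets meet a single $A^+$-coset contained in both. Indeed, the edges found at consecutive junctions agree, because the intervening coset graph has no multiple edges. In particular, $P_a^+\cap P_b^+=A_c^+$.

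Give $P_c^+$ the word metric of $Z_c\cup A_a^+\cup A_b^+$. Give $\Gamma$ the word metric of $S\cup V^{\pm1}\cup\bigcup A_a^+$. Send $\gamma\in\Gamma$ to a point of $P_c^+$ in a $G$-coset of its subtree nearest to $\gamma G$. By the preceding paragraph, this map is a coarsely $C$-Lipschitz retraction. It sends every other $P^+$-coset to a set of diameter at most $C$.

**Filling the edge groups.** By Lemma 3.4 and (T1), we can fill the $A_a^+$ to the $\bar A_a$. The quotient $\Gamma_1$ is $C(R)$-good. Its relations of length at most $L$ lift to $\Gamma$, where $L=C(R)$ may be chosen after the goodness constants. Let $H_c$ be the image of $P_c^+$, marked by $Z_c\cup\bar A_a\cup\bar A_b$. We verify the four hypotheses of Lemma 5.2.

Lifting relations and applying the retraction shows that geodesics of $H_c$ are local quasigeodesics of $\Gamma_1$, with absolute constants, up to scale $L/C$. For large $L$ they are global quasigeodesics. So $H_c$ is undistorted, quasiconvex and hyperbolic, with constants $C(R)$.

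If two distinct $H$-cosets fellow travelled for a long distance, we could lift a long thin quadrilateral of bounded perimeter between them. This would contradict the bound on the retraction. So $\{H_c\}$ is $C(R)$-separated. Elements of $H_a\cap H_b$ therefore have bounded length, and lifting gives $H_a\cap H_b=\bar A_c$. This is hypothesis (1).

Being hyperbolic, $H_c$ is presented by its relations of bounded length, and these lift. So $H_c$ is exactly the quotient of $P_c^+$ by the kernels of $A_a^+\to\bar A_a$ and $A_b^+\to\bar A_b$. It therefore maps to $\bar P_c$, and (T2) gives hypothesis (2).

This description also shows that $H_c$ is the filling of the link gadget given by Lemma 3.4. By Lemma 2.5(a), its torsion elements are conjugate into $P_c$, $\bar A_a$ or $\bar A_b$. Lemma 2.5(c,d), applied to $\Gamma\to\Gamma_1$, gives the rest of (3), and (4).

**Filling the vertex groups.** Apply Lemma 5.2. The quotient is presented by $G$, $V$, the $\bar P_c$ and the relations $z_e=g_u^{-1}g_v$, with the natural identifications. Eliminating $V$ puts it in the form $G_{\Sigma'}(\bar M)$. Two applications of Lemma 2.5(e) give (R3). ∎

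## 7. Proof of the theorem

### Constants

The trivial group realizes the trivial triangle. Increase $R_0$ so that Proposition 5.3 turns this realization into an $R_0$-good one.

Let $R_1$ bound the constants obtained by applying Proposition 6.1, and then Proposition 5.3, to an $R_0$-good realization. Let $R_2$ be the constant $C(R_1)$ of Lemma 5.4. These constants are absolute.

Choose $k$ large enough for those applications, and for Proposition 5.5 with $R=R_2$. Then choose $k'\ge k$ large enough that, in the applications of Lemma 3.4 below, relations of length at most $Ck$ lift. Finally, let $m$ be any odd integer large enough for these choices, and put $n=m^5$.

### The groups $K_c^t$

Let $A_1,A_2,A_3$ be copies of $B$, and enumerate the nonempty words $w_1,w_2,\dots$ in their twelve generators.

Gadget $0$ consists of one strip for each constant of each of three copies $P_1,P_2,P_3$ of the language of $\Theta$. For $t\ge1$, gadget $t$ is the disc for $w_t^n$, padded with trivial letters as needed. We will successively choose values in $A_a$ for the letters of colour $a$, maintaining the following condition.

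**(†)** The generators of $A_a$ and the disc letters chosen so far in $A_a$ satisfy no nontrivial relation of length at most $k'$.

Let $K_c^t$ be the quotient of $A_a*A_b$ by all $m$th powers and by the face relations of type $c$ in discs $1,\dots,t$. Put $K_c^{-1}=K_c^0$.

Apply Lemma 3.4 to the link gadgets over $F_4*F_4$, using (†), and then apply Corollary 2.7. This shows that $\{A_a,A_b\}$ embeds in $K_c^t$ as a malnormal family. It also shows that $K_c^t$ satisfies Burnside axioms that are computable from $t$ and independent of the values of the letters.

Let $\mathcal C_t$ be the class of triangles with edge groups $A_a$, in which each $P_c\ge K_c^t$ is generated by its constants and $(P_c,K_c^t)\models\Theta$.

Suppose the letters of the gadgets before $t$ have been chosen. Regard the letters of gadget $t$ as new constants. Let $\mathcal T_t$ be the recursively enumerable theory of groups $A_a',A_b'\le K_c'\le P_c'$ with these axioms.

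1. The pair $(P_c',K_c')$ satisfies $\Theta$.
2. The group $K_c'$ satisfies the Burnside axioms for discs $1,\dots,t$, and $\{A_a',A_b'\}$ is malnormal in it.
3. The four marked elements of $A_a'$ generate a copy $A_a$ of $B$.
4. No nontrivial word over $A_a$ with at most $k'$ new letters of colour $a$ is trivial in $A_a'$.

**Lemma 7.1.** *Let $M'$ be the triangle of a model of $\mathcal T_t$. Let $M$ be generated by the old constants, and $\bar M$ by all constants. Then $M\in\mathcal C_{t-1}$, conditions (T1) and (T2) hold for $M\le\bar M$, and $\bar M\le M'$ is fine. Also, $M\le M^*$ is fine for every $M\in\mathcal C_{t-1}$.*

*Proof.* Condition (T1) follows from axiom 4. Apply Lemma 3.4 to the link gadget over $K_c^{t-1}$, filling to $\bar A_a,\bar A_b$. Let $\bar K_c$ be the Burnside quotient, of exponent $m$, of the result. It contains $K_c^{t-1}$, and $\{\bar A_a,\bar A_b\}$ is malnormal in it. Its relations of length at most $Ck$ lift to $(K_c^{t-1})^+$.

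Consider the star with centre $\bar K_c$ and leaves $A_a',A_b'$. By axiom 2, its Burnside quotient has the same presentation as $\langle A_a',A_b'\rangle\le K_c'$. By Lemma 3.2, $\bar K_c$ embeds in $K_c'$, and $(K_c';A_a',A_b')$ is $k$-fine over $(\bar K_c;\bar A_a,\bar A_b)$.

The old constants of $K_c'$ therefore generate $K_c^{t-1}$. Proposition 4.1(a) and the universality of $\Theta$ give $M\in\mathcal C_{t-1}$. The same proposition with $J=\bar K_c$, together with transitivity, shows that $\bar M\le M'$ is fine.

Taking $J=K_c^{t-1}$ instead, we see that a relation as in (T2) already holds in $P_c*_{K_c^{t-1}}\bar K_c$. Reducing it in this amalgam uses short relations of $\bar K_c$, and each occurrence of an $\bar A$-letter is used once. Lifting these relations proves (T2).

The last assertion follows by the same argument with an empty gadget. ∎

### Choosing the letters

**Proposition 7.2.** *The letters can be chosen computably so that, for every $t\ge0$, each $M\in\mathcal C_t$ has an $R_2$-good realization of finite type whose relators include the strip relations.*

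*Proof.* Let $M'$ be a model of $\mathcal T_t$, with $M\le\bar M\le M'$ as in Lemma 7.1.

If $t=0$, then $M$ is a fine extension of the trivial triangle, by Lemma 3.2. So it has an $R_0$-good realization with $S=P(M)$.

If $t\ge1$, use the induction hypothesis and Proposition 5.5. They give an $R_0$-good realization of $M$ of finite type in which $w_t^n=1$ and the labels of gadget $t$ lie in $S$.

In either case, Propositions 6.1 and 5.3 give an $R_1$-good realization of $M'$ of finite type, whose relators include the strip relations. By Lemma 5.4, every model of $\mathcal T_t$ thus satisfies a certificate for such a realization.

By compactness, a finite part of $\mathcal T_t$ implies a finite disjunction of these certificates. By the completeness theorem, we can find this finite part by searching through proofs. It contains only finitely many instances of axiom 4. By Lemma 3.3, compute values of the new letters that satisfy those instances and (†).

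With these values, every $M\in\mathcal C_t$ satisfies axioms 1–3 and the chosen instances of axiom 4. So it satisfies a certificate, and Lemma 5.4 gives the required realization. ∎

We need one further precaution in order to pass to infinitely many discs. Let $\Psi_t$ be the quantifier-free sentence expressing the following.

> Let $g$ be a word of length at most $t$ in the constants of one $P_c$. Suppose $g$ is freely equal to a product of at most $t$ conjugates, by words of length at most $t$, of strip relators and of relations of length at most $t$ that hold in the vertex groups. Then $g=1$ in $P_c$.

Here the generators of $A_a$ are the same symbols in both vertex groups that contain it.

Let $\Delta_t$ be the set of equations and inequations that hold between words in the generators of the groups $K_c^t$. By Lemma 7.1, the theory $\mathcal T_{t+1}$ proves each of them. That theory is consistent, by Lemma 3.3, Proposition 4.1(b) and compactness. So $\Delta_t$ is decidable, uniformly in $t$.

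In any model of $\Theta$ for the three pairs together with $\Delta_t$, the constants generate a member of $\mathcal C_t$. By Proposition 7.2 and (R1), the model satisfies $\Psi_t$. We can therefore compute a finite set $\Delta_t'\subseteq\Delta_t$ that, together with $\Theta$, implies $\Psi_t$.

At every later stage $s$, we require the finite part of $\mathcal T_s$ to prove $\Delta_0',\dots,\Delta_{s-1}'$ as well. This is possible because, inductively, these sentences hold in the groups $K_c^{s-1}$. Consequently every $\Delta_t'$ holds in the direct limits
$$K_c^\infty=\varinjlim_tK_c^t .$$

### The finite presentation

All choices were computable, so each $K_c^\infty$ is a recursively presented group of exponent $m$ on eight generators. Let $P_c\ge K_c^\infty$ be given by Proposition 4.1(b).

These groups satisfy $\Theta$ and every $\Delta_t'$, and hence every $\Psi_t$. So the $P_c$ embed in the group $G_\infty$ obtained from $P_1*P_2*P_3$ by identifying the two copies of each $A_a$ and imposing the strip relations.

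For each $c$, choose finitely many relations of $P_c$ that imply all relations of $K_c^\infty$ and of the certified copy of $E$. Let $G$ be the group generated by all the constants, subject to these relations and the strip relations. Then $G$ is finitely presented.

The group $G$ maps onto $G_\infty$, and the composite $E\to G\to G_\infty$ is injective. By (E2), $G$ therefore contains every finitely generated recursively presented group of exponent $m$. In particular, $G$ is infinite.

By the strip relations, $G$ is generated by the twelve generators of $A_1,A_2,A_3$. All relations of the $K_c^\infty$ hold in $G$, so the face relations of every disc hold in $G$. Hence $w_t^n=1$ in $G$ for every $t$, and $G$ has exponent $n=m^5$. ∎

## References

[A1] S. I. Adian, *The Burnside Problem and Identities in Groups*, Springer, 1979.

[A2] S. I. Adian, Random walks on free periodic groups, *Izv. Akad. Nauk SSSR Ser. Mat.* 46 (1982).

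[C] R. Coulon, Partial periodic quotients of groups acting on a hyperbolic space, *Ann. Inst. Fourier* 66 (2016).

[DG] T. Delzant and M. Gromov, Courbure mésoscopique et théorie de la toute petite simplification, *J. Topol.* 1 (2008).

[DGO] F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, *Mem. Amer. Math. Soc.* 245 (2017); arXiv:1111.7048.

[G] M. Gromov, Hyperbolic groups, in *Essays in Group Theory*, Springer, 1987.

[I1] S. V. Ivanov, Weakly finitely presented infinite periodic groups, *Contemp. Math.* 296 (2002).

[I2] S. V. Ivanov, Embedding free Burnside groups in finitely presented groups, *Geom. Dedicata* 111 (2005).

[NA] P. S. Novikov and S. I. Adian, Infinite periodic groups I–III, *Izv. Akad. Nauk SSSR Ser. Mat.* 32 (1968).

[O] A. Yu. Olshanskii, Subgroups of groups finitely presented in Burnside varieties, arXiv:1909.10113.

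[OS] A. Yu. Olshanskii and M. V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups, *Publ. Math. IHÉS* 96 (2002).

[P] P. Papasoglu, An algorithm detecting hyperbolic groups, in *Geometric and Computational Perspectives on Infinite Groups*, Amer. Math. Soc., 1996.

[R] E. Rips, Subgroups of small cancellation groups, *Bull. London Math. Soc.* 14 (1982).
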